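\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}
\newcommand{\proofend}{\hfill$\Box$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{{\bf p}}
\newcommand{\qq}{{\bf q}}
\newcommand{\uu}{{\bf u}}
\newcommand{\zz}{{\bf z}}
\newcommand{\vol}{\mathrm{vol}}

\title{The number of unit distances is $O(n^{1+\eps})$\\
for most polynomial norms of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that under almost every norm of the form $F^{1/D}$, where $F$ is a
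binary form of even degree $D$, any $n$ points in the plane determine at most
$D^2n^{1+O((\log D)^2/D)}$ unit distances. This holds whenever the coefficients
of $F$ are algebraically independent, and it also holds for almost all $F$
with integer coefficients. Thus, for every $\eps>0$, there is a norm given by a
polynomial over $\Z$ that admits only $O(n^{1+\eps})$ unit distances.
\end{abstract}

\section{Introduction}

For a norm $\|.\|$ on $\R^2$, let $u_{\|.\|}(n)$ be the largest number of pairs
at distance $1$ in a set of $n$ points. For which norms is this function close
to linear?

Erd\H{o}s \cite{Er} raised the problem for the Euclidean norm and expected the
answer $n^{1+o(1)}$. In 2026 this was refuted by a construction of OpenAI that
uses number fields of large degree (see \cite{ABG}), and Sawin \cite{Sa}
obtained more than $n^{1.014}$ unit distances for infinitely many $n$. The upper
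bound $O(n^{4/3})$ of Spencer, Szemer\'edi, and Trotter \cite{SST} has recently
been lowered to $O(n^{4/3-\delta})$, with an unspecified $\delta>0$ \cite{OA1}.

The bound $O(n^{4/3})$ is valid for all strictly convex norms, and it is
attained by Valtr's norm \cite{Va}, whose unit circle consists of two parabolic
arcs. Typical norms behave very differently. Matou\v{s}ek \cite{Ma} proved
$u_{\|.\|}(n)=O(n\log n\log\log n)$ for all norms outside a meager set. Alon,
Buci\'c, and Sauermann \cite{ABS} improved this to $n\log n$, which is
asymptotically tight by a result of Greilhuber, Schildkraut, and Tidor
\cite{GST}. (All logarithms in this paper are binary.)

These upper bounds are proved by perturbing the unit circle independently near
each of the unit vectors involved. This needs infinitely many degrees of
freedom, and Matou\v{s}ek asked whether something similar is true in a narrower
class of norms. For recent comments on how little is known about specific
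norms, see MacArthur and Sheffer \cite{MS}. As far as we know, ellipses are the
only algebraic unit circles for which an exponent below $4/3$ has appeared in
the literature.

Here we consider \emph{polynomial norms}, that is, norms $F^{1/D}$ with
$$
F(x,y)=f_0y^D+f_1xy^{D-1}+\cdots+f_Dx^D
$$
a form of even degree $D$. For $D=2$ these are the Euclidean norms. For every
$D$, the forms that define norms make up a cone with nonempty interior in
$\R^{D+1}$. Convexity will play no role, and neither will the order of $\R$. So
for an arbitrary form $F$ of even degree, we let $u_F(n)$ be the largest number
of pairs $\{\pp,\qq\}$ with $F(\pp-\qq)=1$ in a set of $n$ points of~$\C^2$.

We say that \emph{almost all integer forms} of degree $D$ have some property if
the proportion of $(f_0,\ldots,f_D)\in(\Z\cap[-M,M])^{D+1}$ having it tends to
$1$ as $M\to\infty$.

\begin{theorem}\label{t:main}
There is an absolute constant $C_0$ such that for every even $D\ge2$, the bound
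\begin{equation}\label{e:main}
u_F(n)\le D^2n^{1+\eps}\quad\mbox{for all $n$},\qquad
\mbox{where }\ \eps=C_0\frac{(\log D)^2}{D},
\end{equation}
holds
\begin{enumerate}
\item[\rm(i)] for almost all integer forms $F$ of degree $D$, and
\item[\rm(ii)] for every form $F$ of degree $D$ whose coefficients are
algebraically independent over $\Q$.
\end{enumerate}
\end{theorem}

By (ii), the exceptions among the polynomial norms of degree $D$ form a set
that is both meager and of Lebesgue measure zero. We also obtain examples in
closed form, such as\footnote{The coefficients are algebraically independent by
the Lindemann--Weierstrass theorem. On the Euclidean unit circle, the Hessian of
the first term has eigenvalues at least $D$, while that of the second term has
operator norm at most $2\sum_i e^{-\sqrt{p_i}}<3$. So $F^{1/D}$ is a norm for
$D\ge4$.}
$$
F(x,y)=(x^2+y^2)^{D/2}+\frac1{D^2}\sum_{i=0}^De^{-\sqrt{p_i}}x^iy^{D-i},
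$$
where $p_0,p_1,\ldots$ are the primes.

Part (i) is the stronger statement, and (ii) will be deduced from it. It
concerns unit circles defined over $\Q$, which leave no parameter to perturb.
A positive proportion of the integer forms define norms, so (\ref{e:main})
holds for almost all of these. Integer examples can be computed, by means of
the criterion in Proposition~\ref{p:crit}. Some exceptions are unavoidable: for
large $D$, the form $(x^2+y^2)^{D/2}$ violates (\ref{e:main}) by \cite{Sa}.

Since $F$ is homogeneous, (\ref{e:main}) bounds the multiplicity of every
distance. Hence under the norms in the theorem, any $n$ points determine
$\Omega(n^{1-\eps})$ distinct distances. This can be compared with the exponent
$6/7$ obtained for semialgebraic norms in \cite{MS}.

\medskip
The proof goes as follows. We move the points into a number field, we factor
$F=\ell_1\cdots\ell_D$ into linear forms, and we view the unit-distance graph
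under each absolute value of the field. An edge that is long under a given
absolute value is almost annihilated by some $\ell_j$, and we give it the
color~$j$.

Section~\ref{s:graphs} contains the graph theory. In Section~\ref{s:local} we
use it to show that, under any single absolute value, the long edges at a
typical vertex are concentrated in about $(\log D)^2/\eps$ colors. Roughly
speaking, the expansion of the graph confines the points to $D^{O(1/\eps)}$
clusters, and so few clusters cannot be richly connected by lines of generic
directions. On the other hand, two long edges of the same color are extremely
close to parallel. In Section~\ref{s:proof} we apply the product formula to
their determinant. It shows that, on average over the absolute values, two
edges agree in color on only an $O(1/D)$ fraction of their logarithmic length.
For almost all $F$, the two conclusions contradict each other.

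Several ingredients have predecessors. Specializing to a number field, passing
to an extremal subgraph, and integrating over partitions at all places and
scales, with random grids and a distinguished largest cell, are devices from
the two papers \cite{OA1,OA2} on the Euclidean plane. The use of
color-disjoint spanning trees for generic directions comes from the work of
Matou\v{s}ek, P\v{r}\'{\i}v\v{e}tiv\'y, and \v{S}kovro\v{n} \cite{MPS} on
discrete tomography, and Lemma~\ref{l:orient} is a weighted version of the
argument in \cite{MPS} and \cite[Section~2]{Ma}. Lemma~\ref{l:angle} is a gap
principle of the kind familiar from Thue equations and from \cite{Mu}. The main
new step is Proposition~\ref{p:local}, which connects these ideas.

Two natural questions remain open. We do not know whether $u_F(n)=n^{1+o(1)}$
for a typical $F$ of some fixed degree. Our theorem also says nothing about the
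$\ell_D$ norm itself. The zeros of $x^D+y^D$ give the directions of the
diagonals of a regular polygon, and this is exactly the kind of small
configuration that we need to exclude.

\section{Balanced graphs and edge-colored graphs}\label{s:graphs}

Let $0<\eps<1$ and let $G=(V,E)$ be a graph. For $S\subseteq V$ we write
$\nu(S)=|S|/|V|$, we let $e(S)$ be the number of edges with both ends in $S$,
and we let $\vol(S)$ be the sum of the degrees of the vertices in $S$. We call
$G$ \emph{$\eps$-balanced} if $E\ne\emptyset$ and
$e(S)\le\nu(S)^{1+\eps}|E|$ for all $S\subseteq V$. The following observation
is standard.

\begin{lemma}\label{l:bal}
A graph with $n$ vertices and more than $\delta n^{1+\eps}$ edges has an
$\eps$-balanced subgraph of minimum degree at least $\delta$.
\end{lemma}

\heading{Proof. } Take the subgraph induced by a nonempty set $S$ maximizing
$e(S)/|S|^{1+\eps}$. It is $\eps$-balanced. Deleting a vertex leaves at most
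$(1-1/|S|)e(S)$ edges, so all degrees are at least $e(S)/|S|\ge\delta$.
\proofend

\begin{lemma}\label{l:exp}
Let $G$ be $\eps$-balanced, let $Z_0,\ldots,Z_k$ be a partition of $V$ into
nonempty parts, with $Z_0$ a largest part, and let $X$ be the number of edges
joining different parts. Then
\begin{enumerate}
\item[\rm(a)] $\nu(V\setminus Z_0)|E|\le 2X/\eps$;
\item[\rm(b)] $\sum_{i=1}^k\min\bigl(L,\log\frac1{\nu(Z_i)}\bigr)\vol(Z_i)\le6LX$
for every $L\ge1/\eps$.
\end{enumerate}
\end{lemma}

\heading{Proof. } Put $\nu_i=\nu(Z_i)$ and $y_i=\min(1,\eps\log(1/\nu_i))$.
Since $1-2^{-y}\ge\frac12\min(1,y)$ for $y\ge0$, we have
$$
\frac X{|E|}\ge1-\sum_{i=0}^k\nu_i^{1+\eps}
\ge\sum_{i=1}^k\nu_i(1-\nu_i^\eps)\ge\frac12\sum_{i=1}^k\nu_iy_i.
$$
For $i\ge1$ we have $\nu_i\le\frac12$ and thus $y_i\ge\eps$, which gives (a).
If $X_i$ edges leave $Z_i$, then $\vol(Z_i)\le X_i+2\nu_i|E|$. Moreover,
$\min(L,\log(1/\nu_i))\le Ly_i\le L$. So the sum in (b) is at most
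$L\sum_iX_i+2L|E|\sum_i\nu_iy_i\le2LX+4LX$.
\proofend

Next, we consider finite loopless multigraphs with colored edges; the coloring
need not be proper. A \emph{double tree} on a set $Y$ of at least two vertices
is a pair of spanning trees of $Y$ that have no color in common. For example,
two parallel edges of different colors form a double tree. We put
$$
\Phi(m)=\sum_{i=2}^m\frac1{i\log i},\qquad r(N)=100\,\Phi(N),
$$
so that $50\le r(N)=O(\log\log N)$ for $N\ge4$.

\begin{lemma}\label{l:orient}
Let $H$ be an edge-colored multigraph with at most $N$ vertices, $N\ge4$, that
contains no double tree on any subset of its vertices. Let the vertices $z$
have positive weights $w(z)$ with sum $W$. Then $H$ can be oriented so that the
edges leaving any vertex $z$ have at most $r(N)\log(W/w(z))$ colors, and so
that no edge leaves a vertex of weight greater than $W/2$.
\end{lemma}

\heading{Proof. } Write $r=r(N)$. We claim that every vertex set $Y$ with
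$|Y|\ge2$ has a nonempty subset $A$ with $w(A)\le w(Y)/2$ such that the edges
between $A$ and $Y\setminus A$ have at most $r\log(w(Y)/w(A))$ colors.

Given the claim, we begin with the set $Y$ of all vertices, we orient the edges
from $A$ to $Y\setminus A$, and we continue recursively in $A$ and in
$Y\setminus A$. The sets containing a vertex $z$ form a chain
$Y_0\supset Y_1\supset\cdots\supset\{z\}$, and so the number of colors leaving
$z$ is at most $\sum_ir\log(w(Y_i)/w(Y_{i+1}))=r\log(W/w(z))$. A vertex of
weight greater than $W/2$ never belongs to $A$.

Suppose that the claim fails for $Y$. Then the induced multigraph $H[Y]$ is
connected; let it have $k$ colors. We start with no edges on $Y$ and insert the
color classes one by one, in a uniformly random order. Consider a moment with
$m\ge2$ components. Each of the $\lfloor m/2\rfloor\ge m/3$ lightest components
has weight at most $w(Y)/(\lceil m/2\rceil+1)\le w(Y)/\max(2,\sqrt m)$. Hence
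the edges of $H[Y]$ leaving it have more than $\frac r2\log m$ colors, none of
which has been inserted yet.

The expected number of components that the next color joins to some other
component is therefore at least $rm(\log m)/6k$. The number of components drops
by at least half of the number so joined. Consequently, $\Phi(m)$ drops by at
least $r/12k$ in expectation. So the expected number of steps until $Y$ is
connected is at most $12k\Phi(N)/r=0.12k$.

By Markov's inequality, the first $\lfloor k/2\rfloor$ colors connect $Y$ with
probability at least $0.76$. By symmetry, so do the last $\lfloor k/2\rfloor$
colors. For some order both events occur, and this yields a double tree, a
contradiction.
\proofend

\section{Unit-distance graphs under one absolute value}\label{s:local}

We begin by fixing the parameters. Let $\eps$ be as in (\ref{e:main}). The
theorem is trivial for $\eps\ge1$, so we assume $\eps<1$, which implies
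$D>C_0$. We put
$$
L=\frac{10\log D}\eps,\qquad N=\lfloor2^L\rfloor,\qquad r=r(N).
$$
For $C_0\ge32$ we have $L\le D$. Thus $r=O(\log D)$ and $rL=O(D/C_0)$, with
absolute implicit constants. We fix $C_0\ge32$ so large that
\begin{equation}\label{e:param}
30rL\le D/40.
\end{equation}
From now on, the constants in the $O(.)$ notation may depend on $D$, but on
nothing else.

\heading{The determinants. } Let $\ell_j=a_jx+b_jy$, $j\in[D]=\{1,\ldots,D\}$,
be linear forms, for now with indeterminate coefficients. Consider a double tree
on $[m]$, $2\le m\le N$, with colors from $[D]$. With each of its edges
$\{i,i'\}$, of color $j$, we associate the linear form
$\ell_j(\zz_i-\zz_{i'})$. Here $\zz_1,\ldots,\zz_{m-1}$ are unknown points of
the plane and $\zz_m={\bf 0}$. This gives $2m-2$ linear forms in $2m-2$
unknowns.

Their determinant is an integer polynomial, homogeneous in each pair
$(a_j,b_j)$. It is not identically zero. Indeed, let us substitute $\ell_j=x$
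for the colors of the first tree and $\ell_j=y$ for those of the second. Then
the forms vanish simultaneously only if all the $\zz_i$ are $\bf 0$.

For $i\in[D]$, we let $\Psi_i$ be the product of the determinants of all the
finitely many such double trees that avoid the color~$i$. So $\Psi_i$ is a
nonzero integer polynomial that involves neither $a_i$ nor~$b_i$.

\heading{The setting. } Let $\K$ be a field with an absolute value $|.|$. Either
$|.|$ is non-Archimedean, and then we put $\kappa=0$, or $\K\subseteq\C$ and
$|.|$ is the usual absolute value, and then we put $\kappa=1$. Thus
$|a+b|\le2^\kappa\max(|a|,|b|)$, and a term $O(\kappa)$ is zero in the
non-Archimedean case.

Let $F=\ell_1\cdots\ell_D$, where the $\ell_j$ are nonzero linear forms over
$\K$ at which not all of the $\Psi_i$ vanish. Let $\tilde\ell_j$ be $\ell_j$
divided by one of its coefficients of largest absolute value. For
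$\zz=(x,y)\in\K^2$ we define
$$
\rho=\prod_{j=1}^D\max(|a_j|,|b_j|)^{1/D},\qquad
\mu(\zz)=\rho\max(|x|,|y|),\qquad
\lambda_j(\zz)=\rho\,|\tilde\ell_j(\zz)|.
$$
Diameters are always measured by $\mu$. We note that
$\lambda_j(\zz)\le2^\kappa\mu(\zz)$.

A \emph{unit vector} is a $\uu\in\K^2$ with $F(\uu)=1$. Our scaling ensures that
\begin{equation}\label{e:prod}
\lambda_1(\uu)\lambda_2(\uu)\cdots\lambda_D(\uu)=1.
\end{equation}
We define the \emph{color} of $\uu$ as the smallest $j$ minimizing
$\lambda_j(\uu)$, and we put $T(\uu)=\log\mu(\uu)$. By (\ref{e:prod}), we have
$T(\uu)\ge-\kappa$, and $\lambda_j(\uu)\le1$ if $\uu$ has color $j$.

Finally, we choose an index $j_0$ maximizing
$|\Psi_{j_0}(\tilde\ell_1,\ldots,\tilde\ell_D)|$, we call it the
\emph{exceptional color}, and we put
\begin{equation}\label{e:beta}
\beta=-\log|\Psi_{j_0}(\tilde\ell_1,\ldots,\tilde\ell_D)|+c\kappa.
\end{equation}
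The constant $c=c(D)$ is provided by the next lemma. The number $\beta$ measures
how far our $D$ directions are from being generic.

\begin{lemma}\label{l:rigid}
If $c$ is large enough in terms of $D$, then $\beta\ge0$ and the following
holds. Let $t\in\R$, let $2\le m\le N$, and let
$Z_1,\ldots,Z_m\subseteq\K^2$ have diameter at most $2^t$. Suppose that there is
a double tree on $[m]$ that avoids the exceptional color, such that for each of
its edges $\{i,i'\}$, of color $j$, there are $\pp\in Z_i$ and $\qq\in Z_{i'}$
with $\lambda_j(\pp-\qq)\le3^\kappa2^t$. Then $Z_1\cup\cdots\cup Z_m$ has
diameter at most $2^{t+\beta}$.
\end{lemma}

\heading{Proof. } Let $\beta_0=\beta-c\kappa$. The coefficients of the
$\tilde\ell_j$ have absolute value at most $1$, so every factor of $\Psi_{j_0}$
has absolute value at most $2^{O(\kappa)}$ at them. It follows that
$\beta_0\ge-O(\kappa)$, and that every factor has absolute value at least
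$2^{-\beta_0-O(\kappa)}$.

Choose $\zz_i\in Z_i$. For every edge $\{i,i'\}$ of the double tree, of color
$j$, we have $\lambda_j(\zz_i-\zz_{i'})\le2^{t+O(\kappa)}$. Cramer's rule gives
$\mu(\zz_i-\zz_m)\le2^{t+\beta_0+O(\kappa)}$ for all $i$. Hence the union has
diameter at most $2^{t+\beta_0+O(\kappa)}$.
\proofend

For two one-point sets, the lemma says that if $j,j'$ are distinct
non-exceptional colors and $s>0$, then
\begin{equation}\label{e:two}
\max(\lambda_j(\zz),\lambda_{j'}(\zz))\le3^\kappa s
\quad\Longrightarrow\quad\mu(\zz)\le2^\beta s.
\end{equation}

We measure how close to parallel two linearly independent vectors are by
$$
\gamma(\uu,\uu')=\log\frac{2^\kappa\mu(\uu)\mu(\uu')}{\rho^2|\det(\uu,\uu')|}.
$$
This quantity is always nonnegative. We write $a^+=\max(a,0)$.

\begin{lemma}\label{l:angle}
If $\uu$ and $\uu'$ are linearly independent unit vectors of the same color,
then
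$$
\bigl(\min(T(\uu),T(\uu'))-\beta\bigr)^+\le\frac2D\,\gamma(\uu,\uu').
$$
\end{lemma}

\heading{Proof. } Let $j$ be the common color and let $T=T(\uu)$. By
(\ref{e:two}), at most one non-exceptional $i$ has
$\lambda_i(\uu)<2^{T-\beta}$. So $D-2$ of the factors in (\ref{e:prod}) are at
least $2^{T-\beta}$, and the other two are at least $\lambda_j(\uu)$. Using
$\beta\ge0$, we obtain
$$
\frac{\lambda_j(\uu)}{\mu(\uu)}\le2^{-(D-2)(T-\beta)/2-T}\le2^{-D(T-\beta)/2},
$$
and similarly for $\uu'$. One of the coefficients of $\tilde\ell_j$ equals $1$,
so a row operation gives
$$
\rho^2|\det(\uu,\uu')|\le
2^\kappa\max\bigl(\lambda_j(\uu)\mu(\uu'),\,\lambda_j(\uu')\mu(\uu)\bigr).
$$
The lemma follows.
\proofend

By a \emph{unit-distance graph} we mean a graph $G=(V,E)$ with
$V\subset\K^2$ finite, in which $\pp-\qq$ is a unit vector for every edge
$e=\{\pp,\qq\}$. The color of $e$ and the number $T(e)$ are those of $\pp-\qq$;
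they do not depend on the order of $\pp$ and $\qq$. We put
$$
A=\sum_{\pp\in V}\frac1{\deg\pp}\sum_{(e,e')}
\bigl(\min(T(e),T(e'))-2\beta\bigr)^+,
$$
where the inner sum is over all ordered pairs of edges at $\pp$ that have the
same color, with $e=e'$ allowed. (An $\eps$-balanced graph has no isolated
vertices.)

The main result of this section says that long edges force many agreements of
colors. Below, the factor $D/20$ will be played against the factor $2/D$ in
Lemma~\ref{l:angle}.

\begin{prop}\label{p:local}
Every $\eps$-balanced unit-distance graph satisfies
$$
\sum_{e\in E}(T(e)-2\beta)^+\le(\beta+12\kappa)|E|+\frac D{20}\,A.
$$
\end{prop}

\heading{Proof. } Let $E_t$ be the set of edges with $T(e)>t$. We fix
$t\ge\beta$ and call the edges of $E_{t+\beta}$ \emph{long}. Let
$d_j(\pp)$ be the number of long edges of color $j$ at $\pp$. We will prove
\begin{equation}\label{e:level}
|E_{t+\beta}|\le\frac12\Bigl(|E_t|+8\kappa\sum_{e\notin E_t}2^{T(e)-t}\Bigr)
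+\frac D{40}\sum_{\pp\in V}\sum_{j=1}^D\frac{d_j(\pp)^2}{\deg\pp},
\end{equation}
and then integrate over $t$.

\heading{Step 1: cells. } We partition $V$ into nonempty \emph{cells} of
diameter at most $2^t$. For $\kappa=0$, they are the classes of the equivalence
relation $\mu(\pp-\qq)\le2^t$. For $\kappa=1$, we use a grid of half-open cubes
of side $2^{t-1}/\rho$ in $\C^2=\R^4$. A random translate of this grid separates
the ends of an edge $e$ with probability at most $8\cdot2^{T(e)-t}$. So in both
cases we can arrange that the number $X$ of edges joining different cells
satisfies
\begin{equation}\label{e:X}
X\le|E_t|+8\kappa\sum_{e\notin E_t}2^{T(e)-t}.
\end{equation}
Every set of diameter at most $2^t$ meets at most $3^4=81$ cells.

Let $Z_0$ be a largest cell and let $U=V\setminus Z_0$. Every long edge joins
different cells, so we may assume $U\ne\emptyset$. For a cell $Z\ne Z_0$ we put
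$g(Z)=\min(L,\log(1/\nu(Z)))\ge1$.

\heading{Step 2: strips. } For every color $j$ we cover $V$ by \emph{strips}.
For $\kappa=0$, they are the classes of the relation $\lambda_j(\pp-\qq)\le1$.
For $\kappa=1$, they are the preimages in $V$, under $\rho\tilde\ell_j$, of the
squares $[a,a+2)\times[b,b+2)\subset\C$ with $a,b\in\Z$. In both cases:
\begin{itemize}
\item every vertex lies in at most four strips of color $j$;
\item every edge of color $j$ has both ends in some strip of color $j$;
\item any $\pp,\qq$ in the same strip of color $j$ satisfy
$\lambda_j(\pp-\qq)\le3^\kappa$.
\end{itemize}
Put $\theta=(32D^2)^{-1/\eps}$. A strip $S$ is \emph{heavy} if
$|S\cap U|\ge\theta|U|$, and \emph{light} otherwise. There are at most
$4D/\theta$ heavy strips.

We \emph{discard} every edge that has both ends in $S\cap U$ for some light
strip $S$. Since $G$ is $\eps$-balanced, Lemma~\ref{l:exp}(a) shows that the
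number of discarded edges is at most
$$
\sum_{S\ {\rm light}}\nu(S\cap U)^{1+\eps}|E|\le4D\theta^\eps\nu(U)|E|
\le\frac X{4D\eps}\le\frac X4.
$$

We call a cell \emph{special} if it is $Z_0$, or if one of its vertices lies in
two heavy strips of distinct non-exceptional colors. By (\ref{e:two}), the
intersection of two such strips has diameter at most $2^\beta\le2^t$. Since
$D\ge32$, the number of special cells is at most
$$
1+\frac{81}2\Bigl(\frac{4D}\theta\Bigr)^2\le649D^2\cdot D^{6/\eps}
\le D^{10/\eps}=2^L,
$$
and hence at most $N$.

\heading{Step 3: few colors at each vertex. } We are going to assign every long
edge that has not been discarded to one of its ends lying in $U$, in such a way
that the edges assigned to a vertex of a cell $Z$ have at most $5rg(Z)$ colors.
Edges of the exceptional color are assigned to any end in $U$. This uses one
color at each vertex.

Let $H$ be the multigraph whose vertices are the special cells and whose edges
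are the long edges of non-exceptional colors between them. It contains no
double tree. Indeed, an edge of color $j$ has $\lambda_j\le1\le2^t$. So by
Lemma~\ref{l:rigid}, the union of the cells of a double tree would have diameter
at most $2^{t+\beta}$, although it contains both ends of a long edge.

We apply Lemma~\ref{l:orient} to $H$, with the weights $w(Z_0)=3$ and
$w(Z)=2^{-g(Z)}=\max(\nu(Z),2^{-L})$ for $Z\ne Z_0$. The cells other than $Z_0$
have total weight at most $2$. Hence no edge leaves $Z_0$, and the edges leaving
another special cell $Z$ have at most $r(\log5+g(Z))\le4rg(Z)$ colors. We assign
the edges of $H$ to their tails.

Each remaining edge has a non-exceptional color and an end $\pp$ in a
non-special cell $Z$, and we assign it to such an end. We check that this uses
at most two colors at $\pp$. The edges going from $\pp$ to $Z_0$ all have the
same color, for otherwise we would have a double tree on $\{Z,Z_0\}$,
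contradicting Lemma~\ref{l:rigid} as before. An edge going from $\pp$ to $U$
lies in a strip of its own color, and this strip is heavy because the edge was
not discarded. Since $Z$ is not special, there is at most one non-exceptional
color for which $\pp$ lies in a heavy strip. The assignment thus has the
required property.

\heading{Step 4: counting. } For $\pp\in U$, let $J(\pp)$ be the set of colors
of the edges assigned to $\pp$. By Lemma~\ref{l:exp}(b) and (\ref{e:param}),
$$
\sum_{\pp\in U}|J(\pp)|\deg\pp\le5r\sum_{Z\ne Z_0}g(Z)\vol(Z)\le30rLX
\le\frac D{40}X.
$$
The inequality between the arithmetic and geometric means gives
$$
d_j(\pp)\le\frac{10}D\deg\pp+\frac D{40}\cdot\frac{d_j(\pp)^2}{\deg\pp}.
$$
We sum this over $\pp\in U$ and $j\in J(\pp)$. The left-hand sides add up to at
least the number of assigned edges, and the first terms on the right add up to
at most $X/4$. Adding the at most $X/4$ discarded edges and using (\ref{e:X}),
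we arrive at (\ref{e:level}).

It remains to integrate (\ref{e:level}) over $t\in[\beta,\infty)$. The left-hand
side gives $\Sigma:=\sum_e(T(e)-2\beta)^+$. The integral of $|E_t|$ is
$\sum_e(T(e)-\beta)^+\le\Sigma+\beta|E|$. Each edge contributes at most
$1/\ln2<\frac32$ to the integral of $\sum_{e\notin E_t}2^{T(e)-t}$. The double
sum integrates to $A$. Therefore,
$$
\Sigma\le\frac12\bigl(\Sigma+\beta|E|+12\kappa|E|\bigr)+\frac D{40}A,
$$
and the proposition is proved.
\proofend

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We need to keep the error terms $\beta$ small under all absolute values at once.
This is the reason for allowing an exceptional color: it makes the set of
degenerate forms have codimension two.

\begin{lemma}\label{l:R}
There are homogeneous polynomials $R_1,R_2\in\Z[f_0,\ldots,f_D]$ of the same
degree $s\ge1$, coprime in $\Q[f_0,\ldots,f_D]$, such that
$R_1(\ell_1\cdots\ell_D)$ and $R_2(\ell_1\cdots\ell_D)$ lie in the ideal
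generated by $\Psi_1,\ldots,\Psi_D$ in $\Z[a_1,b_1,\ldots,a_D,b_D]$.
\end{lemma}

\heading{Proof. } Let $Y\subset(\PP^1)^D$ be the common zero set of the
$\Psi_i$. A common factor of the $\Psi_i$ involves neither $a_i$ nor $b_i$ for
any $i$, and so it is constant. Hence $\dim Y\le D-2$. The image of $Y$ under the
morphism $(\ell_1,\ldots,\ell_D)\mapsto\ell_1\cdots\ell_D$ is a closed subset of
$\PP^D$, defined over $\Q$, of codimension at least two. So there are two
coprime homogeneous polynomials $R_1,R_2$ over $\Q$, of the same positive degree,
that vanish on it.

Then $R_k(\ell_1\cdots\ell_D)$ vanishes at every common zero of the $\Psi_i$ in
$\C^{2D}$, including those where some $\ell_j$ is zero. By the Nullstellensatz,
it suffices to replace $R_1$ and $R_2$ by suitable integer multiples of a common
power.
\proofend

For an integer form $F$ we write $|F|=\max_i|f_i|$. If $R_1(F)$ and $R_2(F)$ are
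not both zero, we put
$$
\Delta(F)=\gcd(R_1(F),R_2(F))\cdot\frac{|F|^s}{\max(|R_1(F)|,|R_2(F)|)}.
$$
Here is a sufficient condition for (\ref{e:main}).

\begin{prop}\label{p:crit}
There is a constant $c_1=c_1(D)$ such that (\ref{e:main}) holds for every integer
form $F$ of degree $D$ for which $\Delta(F)$ is defined and
$|F|>c_1\Delta(F)^{6D+1}$.
\end{prop}

\heading{Proof. } Suppose that $\Delta(F)$ is defined and that some $n$ points of
$\C^2$ determine more than $D^2n^{1+\eps}$ pairs with $F(\pp-\qq)=1$. These
equations, together with the distinctness of the points, define a nonempty
constructible set over $\Q$. So we may assume that the points have algebraic
coordinates. By Lemma~\ref{l:bal}, we obtain an $\eps$-balanced unit-distance
graph $G=(V,E)$ of minimum degree at least $D^2$.

Let $\K$ be a number field that contains the coordinates and over which $F$
factors as $\ell_1\cdots\ell_D$. By Lemma~\ref{l:R}, not all of the $\Psi_i$
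vanish at these factors. For each place $v$ of $\K$, let $|.|_v$ be the
absolute value extending the usual or the $p$-adic one on $\Q$, and let
$\omega_v=[\K_v:\Q_v]/[\K:\Q]$. The product formula \cite[Chapter~1]{BG} states
that
$$
\sum_v\omega_v\log|a|_v=0\qquad\mbox{for all }a\in\K\setminus\{0\}.
$$
Section~\ref{s:local} applies to each $v$, and we mark the quantities defined
there with the subscript $v$. The colors also depend on $v$, but the graph does
not. We have $\sum_v\omega_v\kappa_v=1$. We put
$$
h_F=\sum_v\omega_v\log\rho_v,\qquad
h(e)=\sum_v\omega_vT_v(e),\qquad
B=\sum_v\omega_v\beta_v.
$$
Each of these sums has finitely many nonzero terms. The product formula, applied
to a nonzero coefficient of each $\ell_j$ and to a nonzero coordinate of the
unit vector of $e$, shows that
\begin{equation}\label{e:low}
h(e)\ge h_F\ge0\qquad\mbox{for all }e\in E.
\end{equation}

\heading{Bounding the agreements. } Let $e,e'$ be edges at a vertex $\pp$, with
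unit vectors $\uu,\uu'$ pointing away from $\pp$. If $\uu$ and $\uu'$ are
linearly independent, then the product formula for $\det(\uu,\uu')$ gives
$$
\sum_v\omega_v\gamma_v(\uu,\uu')=1+h(e)+h(e')-2h_F\le1+h(e)+h(e').
$$
We recall that $\gamma_v\ge0$ and $\beta_v\ge0$ for all $v$. So by
Lemma~\ref{l:angle}, the pair $(e,e')$ contributes at most
$\frac2D(1+h(e)+h(e'))/\deg\pp$ to $\sum_v\omega_vA_v$.

If $\uu'$ is a multiple of $\uu$, then $\uu'=\zeta\uu$ with $\zeta^D=1$, so for
given $\pp$ and $e$ there are at most $D$ such edges $e'$. Since
$(T_v(e)-2\beta_v)^+\le T_v(e)+\kappa_v$, each of these pairs contributes at most
$(h(e)+1)/\deg\pp$. Using $\deg\pp\ge D^2$, we get
$$
\sum_v\omega_vA_v\le\sum_{\pp\in V}\sum_{e\ni\pp}
\Bigl(\frac4D+\frac D{\deg\pp}\Bigr)(h(e)+1)\le\frac{10}D\sum_{e\in E}(h(e)+1).
$$

Now we sum Proposition~\ref{p:local} over all $v$, with the weights $\omega_v$.
This yields
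$$
\sum_{e\in E}h(e)-2B|E|\le(B+12)|E|+\frac12\sum_{e\in E}(h(e)+1).
$$
Hence $\sum_eh(e)\le(6B+25)|E|$, and by (\ref{e:low}),
\begin{equation}\label{e:hF}
h_F\le6B+25.
\end{equation}

\heading{Comparing $h_F$ and $B$ with the coefficients. } If $v$ is
non-Archimedean, then $\rho_v^D=\max_i|f_i|_v$ by Gauss's lemma. If $v$ is
Archimedean, then $\rho_v^D$ is within a factor $2^{O(1)}$ of $|F|$ by Gelfond's
inequality (for both facts see \cite[Section~1.6]{BG}). Thus
\begin{equation}\label{e:gauss}
Dh_F=\log|F|-\log\gcd(f_0,\ldots,f_D)+O(1).
\end{equation}

Next, $\tilde\ell_1\cdots\tilde\ell_D=F/\alpha$ with $|\alpha|_v=\rho_v^D$. By
Lemma~\ref{l:R}, $R_k(F/\alpha)$ is a combination of the values
$\Psi_i(\tilde\ell_1,\ldots,\tilde\ell_D)$ with coefficients of absolute value at
most $2^{O(\kappa_v)}$. In view of (\ref{e:beta}), this means that
$$
\beta_v\le sD\log\rho_v-\log\max(|R_1(F)|_v,|R_2(F)|_v)+O(\kappa_v).
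$$
Summing over $v$ and using (\ref{e:gauss}), we find
$$
B\le s\log|F|-\log\frac{\max(|R_1(F)|,|R_2(F)|)}{\gcd(R_1(F),R_2(F))}+O(1)
=\log\Delta(F)+O(1).
$$
Finally, $\gcd(f_0,\ldots,f_D)$ divides $\gcd(R_1(F),R_2(F))$, which is
$O(\Delta(F))$ because $|R_k(F)|=O(|F|^s)$. Now (\ref{e:hF}) and (\ref{e:gauss})
give $\log|F|\le(6D+1)\log\Delta(F)+O(1)$, as required.
\proofend

\heading{Proof of part (i). } We choose the coefficients of $F$ uniformly from
$\Z\cap[-M,M]$, and we let $M\to\infty$. With probability tending to $1$, we have
$R_1(F)\ne0$ and $|F|\ge\sqrt M$. By Proposition~\ref{p:crit}, it is enough to
show that for every $\eta>0$ there is a bound, independent of $M$, that
$\Delta(F)$ exceeds with probability at most $\eta$ for all large $M$.

The second factor of $\Delta(F)$ is at most $1/|R_1(F/M)|$. It has the desired
property because the real zero set of $R_1$ has measure zero.

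For the first factor we use Ekedahl's sieve (\cite{Ek}, \cite[Lemma~5.1]{Po}):
\emph{If two integer polynomials are coprime over $\Q$, then the upper density
of the integer points at which their values have a common prime divisor greater
than $y$ tends to $0$ as $y\to\infty$.} This leaves us with finitely many primes
$p\le y$. For each of them, the limiting probability that $p^k$ divides $R_1(F)$
tends to $0$ as $k\to\infty$, because the zero set of $R_1$ in $\Z_p^{D+1}$ has
Haar measure zero. So the first factor has the desired property as well.
\proofend

\heading{Proof of part (ii). } Suppose that $F$ has algebraically independent
coefficients and violates (\ref{e:main}). Let $G$ be the corresponding abstract
graph, with $n$ vertices and more than $D^2n^{1+\eps}$ edges. Consider the set of
all forms $F'\in\C^{D+1}$ for which $G$ can be realized on $n$ distinct points of
$\C^2$, with $F'(\pp-\qq)=1$ for all edges $\{\pp,\qq\}$. By Chevalley's theorem,
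this set is constructible and defined over $\Q$. It contains $F$, and hence it
contains a nonempty Zariski open set. But then it contains almost all integer
forms, which contradicts part~(i). Theorem~\ref{t:main} is proved.
\proofend

\heading{Remark. } The polynomials $\Psi_i$, $R_1$, $R_2$ and the constant $c_1$
can all be computed from $D$, although they are enormous. The criterion is
satisfied by whole families of forms. Namely, let $F_0,F_1$ be integer forms
spanning a projective line that misses the set $R_1=R_2=0$; a general line does,
since this set has codimension two. Then $\Delta(F_0+kF_1)$ is bounded for
$k\in\Z$: the first factor divides a fixed nonzero resultant, and the second is
bounded by compactness. So $F_0+kF_1$ satisfies (\ref{e:main}) for all but
finitely many~$k$. If $F_1$ is chosen in the interior of the cone of forms
defining norms, then $F_0+kF_1$ defines a norm for all large~$k$.

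\end{document}
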